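\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_2}
\newcommand{\Zb}{\overline{\mathbb{Z}}_2}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\tb}{\overline{\theta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
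\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}
\title{On the multiple zeros of twisted $L$-functions of arbitrary degree\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a cuspidal automorphic representation of $\GL_r$ over a global function field of odd
characteristic. We prove that $100\%$ of the zeros of the $L$-functions of its quadratic
twists are simple. More precisely, for almost all characters with conductor of degree $N$,
at most $(\log N)^{35}$ of the roughly $rN$ zeros are not simple. The same method bounds by
$(\log N)^{35}$ the geometric Mordell--Weil rank of almost every quadratic twist of an
abelian variety. The field of constants is fixed, and there is no hypothesis on the
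ramification or on the residual Galois representation.

\medskip
\noindent\textit{Keywords.} $L$-functions, function fields, simple zeros, quadratic twists

\noindent\textit{2020 Mathematics subject classification.} Primary 11M38; Secondary 11G40, 11R34, 11R58.
\end{abstract}

\section{Introduction}

Let $\F_q$ be a finite field of odd order, let $C/\F_q$ be a smooth projective geometrically
connected curve, and let $K$ be its function field. By a \emph{Galois representation} of
degree $r$ we mean a continuous homomorphism $\rho:G_K\to\GL_r(\Qb)$ that is unramified
outside finitely many places. Its $L$-function is
\[
L(\rho,T)=\prod_v\det\left(1-T^{\deg v}\Frob_v^{-1}\bigm\vert\rho^{I_v}\right)^{-1},
\]
where $I_v$ is an inertia group and $\Frob_v$ is an arithmetic Frobenius at $v$. By a theorem
of Lafforgue \cite{Laf}, the $L$-function of every cuspidal automorphic representation of
$\GL_r$ over $K$ has this form, with $T=q^{-s}$.

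Let $\cX(N)$ be the set of quadratic characters of $G_K$ whose conductor has degree $N$. It is
empty for odd $N$. The following facts are standard: see \cite[Proposition 3.3]{Shen} for the
first, while the second follows from the trace formula and the
Grothendieck--Ogg--Shafarevich formula.

\begin{lemma}\label{lem:basic}
Fix $\rho$, and let $N$ be even and sufficiently large.
\begin{enumerate}
\item We have $\#\cX(N)\asymp q^N$.
\item For $\chi\in\cX(N)$, the function $L(\rho\otimes\chi,T)$ is a polynomial of degree $rN+O(1)$.
\end{enumerate}
\end{lemma}

We study the zeros of these polynomials for fixed $q$ and $N\to\infty$. Zeros are always
counted with multiplicity.

\begin{definition}
A property holds for \emph{almost all} $\chi\in\cX(N)$ if the number of $\chi\in\cX(N)$ for
which it fails is $O(q^N(\log N)^{-1/10})$.
\end{definition}

Montgomery's pair correlation conjecture \cite{Mon} implies that $100\%$ of the zeros of the
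Riemann zeta function are simple. The random matrix models of Katz and Sarnak \cite{KS}
predict the same for families of primitive $L$-functions. We prove this prediction for
quadratic twists over function fields, along with two related statements:
\begin{enumerate}
\item For an irreducible $\rho$ of any degree, the proportion of simple zeros of
$L(\rho\otimes\chi,T)$ tends to $1$ for almost all $\chi$ (Theorem \ref{thm:simple}).
\item The twists of two different cuspidal representations by the same character typically
have very few zeros in common (Corollary \ref{cor:aut}).
\item Very few zeros are roots of unity times a given constant (Theorem \ref{thm:roots}).
This bounds Mordell--Weil ranks over $K\Fb_q$ (Corollary \ref{cor:rank}).
\end{enumerate}

When the conductor is fixed and $q\to\infty$, such questions can be answered by computing
monodromy groups, see \cite{Cha, KS, CFJ}. For fixed $q$ the closest result is due to Bui and
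Florea \cite[Corollary 2.2]{BF}. Using pair correlation, they show that at least
$67.25\%$ of the zeros of quadratic Dirichlet $L$-functions over $\F_q(t)$ are simple on
average; this is the case of the trivial representation. A proportion of this size is now
known unconditionally for the Riemann zeta function \cite{AF}. We know of no earlier result,
for any $\rho$ and any fixed $q$, in which the proportion tends to $1$. In a different
direction, Koymans--Pagano--Shusterman \cite{KPS} and Shen \cite{Shen} have used $2$-adic
methods to show that $100\%$ of the $L$-functions of quadratic characters are non-zero at the
central point. Our method is also $2$-adic, but it concerns the bulk of the zeros and applies
in every degree.

\begin{theorem}\label{thm:simple}
Let $\rho$ be a Galois representation whose irreducible constituents are pairwise
non-isomorphic. For almost all $\chi\in\cX(N)$, all but at most $(\log N)^{35}$ zeros of
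$L(\rho\otimes\chi,T)$ are simple.
\end{theorem}

\begin{corollary}\label{cor:aut}
Let $\pi$ and $\pi'$ be non-isomorphic cuspidal automorphic representations of
$\GL_r(\mathbb{A}_K)$ and $\GL_{r'}(\mathbb{A}_K)$. Regard $L$-functions as functions of $q^{-s}$.
\begin{enumerate}
\item The proportion of simple zeros of $L(s,\pi\otimes\chi)$, averaged over $\chi\in\cX(N)$,
is $1-O((\log N)^{-1/10})$.
\item For almost all $\chi\in\cX(N)$, the functions $L(s,\pi\otimes\chi)$ and
$L(s,\pi'\otimes\chi)$ have at most $(\log N)^{35}$ common zeros.
\end{enumerate}
\end{corollary}

The zeros are inverse eigenvalues of Frobenius on a cohomology group. Semisimplicity of this
action is an open conjecture in general, already when $\rho$ comes from an elliptic curve. We
do not assume it. For almost all twists, Theorem \ref{thm:simple} proves it on a direct
summand of codimension at most $(\log N)^{35}$.

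Our second theorem holds for all representations.

\begin{theorem}\label{thm:roots}
Let $\rho$ be a Galois representation and let $\alpha\in\Qb^\times$. For almost all
$\chi\in\cX(N)$, the polynomial $L(\rho\otimes\chi,T)$ has at most $(\log N)^{35}$ zeros $\tau$
such that $\tau/\alpha$ is a root of unity.
\end{theorem}

\begin{corollary}\label{cor:rank}
Let $\mathbf{A}/K$ be an abelian variety. For almost all $\chi\in\cX(N)$, the quadratic twist
$\mathbf{A}^\chi$ satisfies
\[
\operatorname{rank}\mathbf{A}^\chi(K\Fb_q)\le(\log N)^{35}.
\]
\end{corollary}

The classical bound of Ogg and Shafarevich for this rank is $2N\dim\mathbf{A}+O(1)$. We have not
optimised the exponents $35$ and $1/10$. We do not prove the stronger expectation that
$L(\rho\otimes\chi,T)$ is almost always squarefree when $\rho$ is irreducible; see Remark
\ref{rmk:limit}.

The proof starts from the congruence $\chi\equiv1\pmod 2$. It shows that a prime $P$ at which
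$\chi$ ramifies contributes $r\deg P$ zeros, which cluster $2$-adically around roots of unity
$\zeta$. Zeros in different clusters are distinct, so the problem is to separate the zeros
within one cluster. We describe a cluster by one power series $M(T)$, with coefficients in an
order built from the image of $\rho$. We then vary a second ramified prime $Q$. This replaces
$M$ by $M+4h$, and a reciprocity law expresses the leading digit of $h$ in terms of $\Frob_Q$.
A multiple zero forces this digit to lie on a hypersurface of small degree. When $\zeta$ has
large order the digit ranges over a vector space over a large field, so this is unlikely. In
this way one $2$-adic digit suffices, however degenerate $\rho$ is modulo powers of $2$.

The reciprocity law is a version of R\'edei's \cite{Red}, in its interpretation by Massey
products \cite{Mor}. Comparing twists that differ in one prime by means of Frobenius elements
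in a governing field is an idea that we take from Smith \cite{Smi}. Detecting zeros by
cocycles, and testing these against the tame relation, is also the starting point of
\cite{KPS, Shen}.

In Section \ref{sec:mod2} we locate the zeros modulo $2$ and state the key estimate,
Proposition \ref{prop:key}. In Section \ref{sec:local} we construct $M(T)$, and in Section
\ref{sec:vary} we study its dependence on $Q$. Section \ref{sec:proof} contains the proofs of
the two theorems, and Section \ref{sec:cor} those of the corollaries.

\subsection{Notation and classical results}\label{sec:notation}

We write $\Zb$ for the ring of integers of $\Qb$ and $|\cdot|$ for the $2$-adic absolute value.
The map $\deg:G_K\to\widehat\Z$ is normalised by $\deg\Frob_v=\deg v$. For an open $U'\subseteq C$
we write $\overline{U'}$ for the base change to $\Fb_q$, and $F$ for the geometric Frobenius acting
on its cohomology. For an integer $n\ge1$, let $b(n)$ be the largest power of $2$ dividing
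$n$, and let $m(n)$ be the multiplicative order of $2$ modulo $n/b(n)$.

Fix a finite non-empty set of places $\Sigma$, containing those where $\rho$ ramifies, such that
$U=C\setminus\Sigma$ has trivial Picard group. A \emph{prime} is a closed point of $U$; we
identify it with a fixed generator of its ideal. Let $\cD(N)$ be the set of products
$D=\xi P_1\cdots P_j$, where the $P_i$ are distinct primes of total degree $N$ and $\xi$ runs
over representatives of the finite group of units on $U$ modulo squares. Write $\chi_D$ for the
character of $K(\sqrt D)/K$. Every $\chi\in\cX(N)$ is $\chi_D$ for a unique $D$, whose degree is
$N-O(1)$. There are $O(q^n/n)$ primes of degree $n$, and $\#\cD(n)\ll q^n$. All implied constants
depend only on $K$, $\rho$ and $\Sigma$.

For an affine open $U'\subset C$, the cohomology of $\pi_1(U')$ with finite $2$-primary
coefficients agrees with \'etale cohomology \cite[Proposition II.2.9]{Mil}. In particular it is
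finite, and it vanishes in degrees above $2$.

The tame Galois group of the completion $K_P$ at a prime of degree $d$ is the profinite group
\begin{equation}\label{eq:tame}
H=\langle x,y\mid yxy^{-1}=x^{q^d}\rangle,
\end{equation}
where $x$ generates inertia and $y$ is a Frobenius \cite[Theorem 7.5.3]{NSW}. It has
cohomological dimension $1$ at the characteristic of $K$, so it lifts to a subgroup of
$G_{K_P}$. On unramified $2$-primary modules, $H$ and $G_{K_P}$ have the same cohomology.

Finally, we need the effective Chebotarev theorem.

\begin{theorem}[{\cite[Proposition 6.4.8]{FJ}}]\label{thm:cheb}
Let $K'/K$ be a finite Galois extension of genus $g'$, with group $\cG$, and let $\cG_0$ be the
subgroup fixing the constants of $K'$. Let $\mathcal{C}$ be a union of conjugacy classes
contained in the coset of $\cG_0$ formed by the images of elements of degree $n$. The number of
unramified places of degree $n$ with Frobenius in $\mathcal{C}$ is
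\[
\frac{\#\mathcal{C}}{\#\cG_0}\cdot\frac{q^n}{n}\left(1+O_K\bigl((\#\cG_0+g')q^{-n/2}\bigr)\right).
\]
\end{theorem}

\section{The zeros of twisted $L$-functions modulo $2$}\label{sec:mod2}

For $D\in\cD(N)$ with $N\ge1$, let $U_D\subset U$ be the complement of the primes dividing $D$,
and let $L_D(T)$ be the Euler product of $\rho\otimes\chi_D$ over $U_D$. Inertia at a prime
dividing $D$ acts through $-1$, so $H^2_c$ vanishes and
\[
L_D(T)=\det\left(1-TF\bigm\vert H^1_c(\overline{U_D},\rho\otimes\chi_D)\right).
\]
This polynomial is divisible by $L(\rho\otimes\chi_D,T)$ and depends only on the
semisimplification of $\rho$. Its zeros are $2$-adic units, since $F$ is an automorphism of a
lattice.

Until the end of the proof of Theorem \ref{thm:main}, we assume that $\rho$ is a direct sum of
pairwise non-isomorphic irreducible representations, of degrees $r_i$. We also fix
$\alpha\in\Qb^\times$. A zero $\tau$ of $L_D$ is \emph{exceptional} if it is a multiple zero or if
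$\tau/\alpha$ is a root of unity. Our goal is the following statement.

\begin{theorem}\label{thm:main}
For all but $O(q^N(\log N)^{-1/10})$ elements $D\in\cD(N)$, the polynomial $L_D$ has
$O((\log N)^{34})$ exceptional zeros.
\end{theorem}

Let $\rho'=\rho^\vee(1)$. We may assume that $\rho$ and $\rho'$ are block diagonal with entries
in the ring of integers $\cO$ of a finite extension of $\mathbb{Q}_2$. Let $\lambda$ be a
uniformiser of $\cO$, and let $A=\prod_i\Mat_{r_i}(\Qb)$ be the algebra of block diagonal
matrices. To detect multiple zeros we adjoin an element $\eps$ with $\eps^2=0$ and set
\[
\rho^\sharp(g)=(1+\eps\deg g)\,\rho'(g)\in\GL_r(\cO[\eps]).
\]
Let $R$ be the $\cO$-span of $\rho^\sharp(G_K)$. It is an $\cO$-algebra, free of finite rank.

\begin{lemma}\label{lem:span}
We have $R\otimes_\cO\Qb=A[\eps]$.
\end{lemma}
\begin{proof}
By the density theorem, the subalgebra $R\otimes\Qb$ of $A[\eps]$ surjects onto $A$. The kernel is
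a sub-bimodule of $\eps A$, hence a sum of some of the blocks $\eps\Mat_{r_i}(\Qb)$. Suppose
that the $i$-th block is missing. Then $R\otimes\Qb$ acts on $\Qb[\eps]^{r_i}$ through the
semisimple algebra $A$, so the submodule $\eps\Qb^{r_i}$ has a stable complement. This gives a
matrix $X$ with $\deg(g)\cdot\operatorname{Id}=X-\rho'_i(g)X\rho'_i(g)^{-1}$ for all $g$. Taking
traces gives a contradiction.
\end{proof}

\begin{definition}
Let $\nu$ be the exponent of the finite group $(R/\lambda R)^\times$. The \emph{level} of
$\zeta\in\Fb_2^\times$ is the order of $\zeta^\nu$. The level of a zero of $L_D$ is the level of its
reduction.
\end{definition}

Levels are odd, and at most $\nu e$ elements have level $e$. Note that $\nu$ also annihilates the
images of $\rho$ and $\rho'$ modulo $\lambda$.

\begin{lemma}\label{lem:mod2}
There is a constant $e_0\ge1$ such that the following hold for every $D$ of positive degree.
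\begin{enumerate}
\item The number of zeros of $L_D$ with a given reduction is at most $O(1)+r\sum_{P\mid D}b(\deg P)$.
\item If $L_D$ has a zero of level $e>e_0$, then $e$ divides the degree of a prime factor of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the Euler product of $\rho$ over $U$ as $L^+/L^-$, with $L^\pm\in1+T\cO[T]$. Comparing Euler
factors and using $\chi_D\equiv1\pmod2$, we find
\begin{equation}\label{eq:mod2}
L_D(T)\,L^-(T)\equiv L^+(T)\prod_{P\mid D}\det\left(1-T^{\deg P}\rho(\Frob_P^{-1})\right)\pmod 2.
\end{equation}
The number of zeros reducing to $\zeta$ is the multiplicity of $\zeta$ as a root of
$L_D\bmod\lambda$. Over $\Fb_2$, the factor at $P$ is a product of $r$ binomials $1-aT^{\deg P}$
with $a^\nu=1$. A root of such a binomial has multiplicity $b(\deg P)$, and its level divides
$\deg P$. It remains to take $e_0$ at least as large as the levels of the roots of
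$L^+\bmod\lambda$.
\end{proof}

\begin{remark}
For $K=\F_q(t)$ and trivial $\rho$, the congruence \eqref{eq:mod2} is the description of
hyperelliptic $L$-polynomials modulo $2$ in \cite[Lemma 5.3]{BLV} and
\cite[Proposition 2.4]{CDF}. Congruences of this kind for elliptic curves appear in \cite{Hal}.
\end{remark}

The main step towards Theorem \ref{thm:main} is an estimate for a single cluster of zeros.

\begin{proposition}\label{prop:key}
After enlarging $e_0$, there is a constant $C_0$ with the following property. Let $\zeta$ have
level $e>e_0$, and let $P$ be a prime whose degree $d$ is divisible by $e$. Let
$E\in\bigcup_n\cD(n)$ have no prime factor of degree divisible by $e$. Let $d'$ be an integer with
\[
e\nmid d',\qquad d'\ge C_0\,(m(e)+\log d).
\]
Then the number of primes $Q\nmid E$ of degree $d'$ such that $L_{PEQ}$ has an exceptional zero
reducing to $\zeta$ is
\[
\ll b(d)\,2^{-m(e)/2}\,\frac{q^{d'}}{d'}.
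\]
\end{proposition}

\section{A local equation for the zeros}\label{sec:local}

From now until the end of Section \ref{sec:keyproof} we fix $\zeta,P,E,d'$ as in Proposition
\ref{prop:key}. Let $\cQ$ be the set of primes of degree $d'$ that do not divide $E$. Let $S'$
consist of $\cQ$ and the prime factors of $E$, so that no element of $S'$ has degree divisible
by $e$. Put
\[
S=\Sigma\cup\{P\}\cup S',\qquad U_S=C\setminus S,\qquad\Gamma=\pi_1(U_S).
\]
We fix $\phi\in\Gamma$ of degree $1$. We write $x,y\in\Gamma$ for the images of the generators
\eqref{eq:tame} at $P$.

\subsection{Cohomology in characteristic $2$}

Let $k=(\cO/\lambda)(\zeta)$, $\Rb=R\otimes_\cO k$ and $\eta=\zeta^\nu$. Define
$\tb:\pi_1(U)\to\Rb^\times$ by $\tb(g)=\rho^\sharp(g)\zeta^{\deg g}$. Since
$\tb(g)^\nu=\eta^{\deg g}$, we have
\begin{equation}\label{eq:unit}
\tb(g)-1\in\Rb^\times\quad\text{whenever }e\nmid\deg g.
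\end{equation}
This applies in particular to $g=\phi$. Every left $\Rb$-module is a Galois module through $\tb$.
We call a Galois module \emph{admissible} if it is a finite left $\Rb$-module or the $k$-linear
dual of one.

\begin{lemma}\label{lem:coh}
If $e_0$ is large enough, the following hold for every admissible $V$.
\begin{enumerate}
\item $H^i(K_v,V)=0$ for all $i$ and all $v\in S\setminus\{P\}$.
\item $H^0(\Gamma,V)=0$, and $c\mapsto c(x)$ is an isomorphism $H^1(\Gamma,V)\to V^y$.
\item Restriction is an isomorphism $H^2(\Gamma,V)\to H^2(K_P,V)\cong V/(y-1)V$.
\end{enumerate}
\end{lemma}
\begin{proof}
The composition factors of $V\otimes_k\Fb_2$ have the form $V_0\otimes\zeta^{\pm\deg}$, where
$V_0$ is a simple $R\otimes\Fb_2$-module or the dual of one. There are finitely many such $V_0$,
and they do not depend on $\zeta$. Consider the finite-dimensional spaces $H^j(\overline U,V_0)$,
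and $H^j(I_v,V_0)$ for $v\in\Sigma$. Twisting multiplies their Frobenius eigenvalues by
$\zeta^{\pm1}$ and $\zeta^{\pm\deg v}$ respectively. Outside a finite set of $\zeta$, none of the
resulting eigenvalues equals $1$. For large $e_0$, the Hochschild--Serre spectral sequence
therefore gives $H^i(U,V)=0$, and $H^i(K_v,V)=0$ for $v\in\Sigma$.

For $v\notin\Sigma$, both $H^0(I_v,V)$ and $H^1(I_v,V)$ are isomorphic to $V$, because Tate twists
are trivial in characteristic $2$. So (1) for $v\in S'$ follows from \eqref{eq:unit}. As $V$ has
no cohomology on $U$, the localisation sequence shows that the residue maps give isomorphisms
\[
H^i(U_S,V)\longrightarrow\bigoplus_{v\in S\setminus\Sigma}H^{i-1}\bigl(G_{K_v}/I_v,H^1(I_v,V)\bigr).
\]
Only $v=P$ contributes, which proves (2) and (3).
\end{proof}

\subsection{Removing the tame relation at $P$}

Let $\cO'\subset\Zb$ be the unramified extension of $\cO$ with residue field $k$, and let
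$[\zeta]\in\cO'$ be the Teichm\"uller lift of $\zeta$. Let $\Delta$ be the largest quotient of
$\Gamma$ of exponent $2$, which is finite. Put
\[
\Lambda=\cO'[[u]],\qquad T=[\zeta]+u,\qquad R_\Lambda=R\otimes_\cO\Lambda,\qquad\cA=R_\Lambda[\Delta].
\]
Let $J\subset\cA$ be the ideal generated by $\lambda$, $u$ and the augmentation ideal of $\Delta$.
The ring $\cA$ is $J$-adically complete, and $\cA/J=\Rb$. Denoting by $[g]$ the image of $g$ in
$\Delta$, we lift $\tb$ to
\[
\theta:\Gamma\to\cA^\times,\qquad\theta(g)=\rho^\sharp(g)\,T^{\deg g}\,[g].
\]
Every left $\cA$-module becomes a $\Gamma$-module. We now enlarge $\Gamma$ so that the relation
\eqref{eq:tame} no longer holds.

\begin{lemma}\label{lem:ext}
There are an extension of profinite groups
$0\to\cA\xrightarrow{\iota}\tilde\Gamma\to\Gamma\to1$, inducing the given action on $\cA$, and lifts
$\tilde x,\tilde y$ of $x,y$ such that
$\tilde y\tilde x\tilde y^{-1}\tilde x^{-q^d}=\iota(1)$.
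\end{lemma}
\begin{proof}
Given an extension of $H$ by $\Rb$ and lifts of $x$ and $y$, let
$\omega=\tilde y\tilde x\tilde y^{-1}\tilde x^{-q^d}\in\Rb$. Changing $\tilde x$ by $a\in\Rb$ changes
$\omega$ by $(y-1)a$, and changing $\tilde y$ has no effect. If $\omega=0$, the extension splits by
\eqref{eq:tame}. Hence $\omega$ defines an injective homomorphism $H^2(H,\Rb)\to\Rb/(y-1)\Rb$. It
is bijective because the two groups have the same order. By Lemma \ref{lem:coh}(3), there is an
extension of $\Gamma$ by $\Rb$ with lifts for which $\omega=1$.

Since $H^3(\Gamma,\cdot)$ vanishes, a $2$-cocycle defining this extension lifts successively to each
$\cA/J^n$, and hence to $\cA$. Lifting $\tilde x$ and $\tilde y$ to the resulting extension, we get
$\omega\in1+J$. Right multiplication by $\omega$ is an automorphism of the $\Gamma$-module $\cA$.
Composing $\iota$ with it gives the result.
\end{proof}

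Fix a lift $\tilde\phi$ of $\phi$. For a finitely generated left $\cA$-module $W$, let $Z(W)$ be the
group of continuous $1$-cocycles $c:\tilde\Gamma\to W$ such that $c(\iota(a))=a\,c(\iota(1))$ for all
$a\in\cA$. Applying such a cocycle to $\tilde y\tilde x=\iota(1)\tilde x^{q^d}\tilde y$ gives
\begin{equation}\label{eq:fox}
c(\iota(1))=\Bigl(\theta(y)-\sum_{i=0}^{q^d-1}\theta(x)^i\Bigr)c(\tilde x)+\bigl(1-\theta(x)^{q^d}\bigr)c(\tilde y).
\end{equation}

\begin{lemma}\label{lem:free}
The map $Z(W)\to W^2$ given by $c\mapsto(c(\tilde x),c(\tilde\phi))$ is bijective.
\end{lemma}
\begin{proof}
By passing to the inverse limit, we may assume that $W$ is finite. Let $c$ be in the kernel, and
suppose first that $JW=0$. Then $x$ acts trivially, so \eqref{eq:fox} gives $c(\iota(1))=0$. Thus
$c$ is a cocycle on $\Gamma$ with $c(x)=0$. By Lemma \ref{lem:coh}(2) it is a coboundary. Since it
vanishes at $\phi$, it is zero by \eqref{eq:unit}. For general $W$, this argument shows that $c$ takes
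values in $JW$, then in $J^2W$, and so on. This proves injectivity.

For $w\in W$, the map $\iota(a)\mapsto aw$ extends to a cocycle on $\tilde\Gamma$ if and only if the
image of the extension class under $a\mapsto aw$ is zero in $H^2(\Gamma,W)$. This image is additive in
$w$. When extensions exist, they form a coset of $Z^1(\Gamma,W)$. Therefore
\[
\#Z(W)\ge\frac{\#W\cdot\#Z^1(\Gamma,W)}{\#H^2(\Gamma,W)}
=(\#W)^2\,\frac{\#H^1(\Gamma,W)}{\#H^0(\Gamma,W)\cdot\#H^2(\Gamma,W)}.
\]
The last fraction is multiplicative in short exact sequences, and by Lemma \ref{lem:coh} it equals
$1$ when $JW=0$. So it is always $1$, and the map is surjective.
\end{proof}

For $Q\in\cQ$, the character $\chi_{PEQ}$ of $\Delta$ defines a ring homomorphism $\cA\to R_\Lambda$,
written $a\mapsto a_Q$. This makes $R_\Lambda$ a left $\cA$-module. Put $\theta_Q(g)=\theta(g)_Q$.

\begin{definition}
Let $c_Q\in Z(R_\Lambda)$ be the cocycle for this module structure with $c_Q(\tilde x)=1$ and
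$c_Q(\tilde\phi)=0$. We set $M_Q=c_Q(\iota(1))\in R_\Lambda$.
\end{definition}

The maps $a\mapsto a_Q$ all agree modulo $2$, so by uniqueness $c_Q\bmod2$ does not depend on $Q$.
Since $\theta_Q(x)=-1$ and $q$ is odd, Equation \eqref{eq:fox} becomes
\begin{equation}\label{eq:M}
M_Q=\theta_Q(y)-1+2c_Q(\tilde y).
\end{equation}
If $\tau\in\Zb$ reduces to $\zeta$, we write $M_Q(\tau)\in R\otimes\Zb\subset A[\eps]$ for the value at
$u=\tau-[\zeta]$.

\begin{lemma}\label{lem:zero}
Let $\tau$ be a zero of $L_{PEQ}$ that reduces to $\zeta$, and write $M_Q(\tau)=X+\eps X'$ with
$X,X'\in A$. Then $\det X=0$. If $\tau$ is a multiple zero, then also $\Tr(\adj(X)X')=0$.
\end{lemma}
\begin{proof}
Let $\chi=\chi_{PEQ}$ and $\mathcal{H}=H^1(\overline{U_S},\rho'\otimes\chi)$. The Euler product of
$\rho\otimes\chi$ over $U_S$ is a polynomial multiple of $L_{PEQ}$. By Poincar\'e duality, its zeros
are the eigenvalues of $F$ on $\mathcal{H}$. So the kernel of $(F-\tau)^2$ on $\mathcal{H}$ has dimension
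$j\ge1$, and $j\ge2$ if $\tau$ is a multiple zero.

Let $\cO_1$ be the ring of integers of a finite extension of $\mathbb{Q}_2$ containing $\cO'$ and $\tau$.
Make $W=\cO_1[\eps]^r$ an $\cA$-module through $a\mapsto a_Q(\tau)$. The group $\Gamma$ acts on $W$ by
the twist of $\rho'\otimes\chi$ by $(\tau(1+\eps))^{\deg}$. Hence
$H^1(\overline{U_S},W)\otimes_{\cO_1}\Qb=\mathcal{H}[\eps]$, and its Frobenius invariants form the kernel
of $F-\tau(1+\eps)$. This kernel consists of the elements $h_1+\eps h_2$ with $(F-\tau)h_1=0$ and
$(F-\tau)h_2=\tau h_1$, so it has dimension $j$. By Hochschild--Serre, $H^1(\Gamma,W)$ has
$\cO_1$-rank at least $j$.

As $\theta(\phi)-1$ is a unit, each class in $H^1(\Gamma,W)$ contains a unique cocycle $c$ with
$c(\phi)=0$. Its inflation lies in $Z(W)$, so by Lemma \ref{lem:free} it equals $c_Q(\cdot)w$, where
$w=c(x)$. Evaluating at $\iota(1)$ gives $M_Q(\tau)w=0$. Thus the kernel of $M_Q(\tau)$ on
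$\Qb[\eps]^r$ has $\Qb$-dimension at least $j$.

Over $\Qb[\eps]$, the matrix $M_Q(\tau)$ is equivalent to a diagonal matrix with entries in
$\{1,\eps,0\}$. Its determinant is therefore divisible by $\eps$, and is zero if $j\ge2$. This
determinant equals $\det X+\eps\Tr(\adj(X)X')$.
\end{proof}

\section{Variation of one ramified prime}\label{sec:vary}

\subsection{A reciprocity law}

By \eqref{eq:M}, all the $M_Q$ have the same image $\Mb=\tb(y)-1$ in $\Rb$. Define
\[
V=\Rb/\Rb\,\Mb,\qquad Y=\Rb/(\Rb\,\Mb+\Mb\,\Rb),\qquad V^*=\Hom_k(V,Y).
\]
We give $Y$ the trivial Galois action. Then $V$ and $V^*$ are admissible, and evaluation is an
equivariant pairing $\langle\cdot,\cdot\rangle:V\times V^*\to Y$. All these modules are killed by $2$, so
signs play no role in the cochain computations below. We write $\partial$ for the coboundary.

Let $v_0\in V$ be the class of $1$, and let $w_0\in V^*$ be the projection $V\to Y$. Both are fixed by
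$y$. The image of $c_Q$ in $V$ vanishes on $\iota(\cA)$. It is therefore a cocycle $c:\Gamma\to V$,
independent of $Q$, with $c(x)=v_0$. By Lemma \ref{lem:coh}(2), we can also fix a cocycle
$c^*:\Gamma\to V^*$ with $c^*(x)=w_0$.

By Lemma \ref{lem:coh}(1), both cocycles are coboundaries on every decomposition group above
$S\setminus\{P\}$. In particular they vanish on all inertia groups above $S'$, so they factor through
$\pi_1(U\setminus\{P\})$. Since $U\setminus\{P\}$ has trivial Picard group, the class of $c\cup c^*$ lies in
\[
H^2(U\setminus\{P\},Y)=\operatorname{Br}(U\setminus\{P\})[2]\otimes Y.
\]
Its local invariants vanish away from $P$. Their sum is zero, so the class is trivial. We fix a
continuous cochain $z:\pi_1(U\setminus\{P\})\to Y$ with $\partial z=c\cup c^*$, that is,
\begin{equation}\label{eq:z}
z(gg')=z(g)+z(g')+\langle c(g),g\,c^*(g')\rangle.
\end{equation}
For $g$ with $e\nmid\deg g$, we use \eqref{eq:unit} to define
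\[
\beta(g)=z(g)+\bigl\langle(\tb(g)-1)^{-1}c(g),\,c^*(g)\bigr\rangle\in Y.
\]

\begin{lemma}\label{lem:recip}
Let $Q,Q'\in\cQ$ be distinct, and suppose that $QQ'$ is a square in $K_v$ for all $v\in\Sigma\cup\{P\}$.
Then $M_{Q'}=M_Q+4h$ for some $h\in R_\Lambda$. For any choice of Frobenius elements, the image of $h$ in
$Y$ is $\beta(\Frob_Q)+\beta(\Frob_{Q'})$.
\end{lemma}
\begin{proof}
Write $\chi_{QQ'}=1-2\psi$, where $\psi$ takes values in $\{0,1\}$. Then
$\theta_{Q'}=(1-2\psi)\theta_Q$, and $\psi$ vanishes on the decomposition groups at $\Sigma\cup\{P\}$. The
function $\tilde f=(c_{Q'}-c_Q)/2$ takes values in $R_\Lambda$. By \eqref{eq:M} we have $M_{Q'}=M_Q+4h$
with $h=\tilde f(\tilde y)$. The cocycle identities give
\begin{align*}
\tilde f(gg')&=\tilde f(g)+\theta_Q(g)\tilde f(g')-\psi(g)\theta_Q(g)c_{Q'}(g'),\\
\tilde f(\iota(a))&=\tfrac12(a_{Q'}-a_Q)M_Q+2a_{Q'}h.
\end{align*}
The second expression maps to zero in $V$. So the image of $\tilde f$ in $V$ is a cochain
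$f:\Gamma\to V$ with
\[
\partial f=\psi\cup c,\qquad f(x)=0,
\]
and the image of $h$ in $Y$ is $\langle f(y),w_0\rangle$. It follows that
\[
\gamma=f\cup c^*+\psi\cup z
\]
is a $2$-cocycle on $\Gamma$ with values in $Y$. We compute its local invariants, which lie in $Y$ and
vanish outside $S$.

At $P$ we have $\psi=0$, so $f$ is a cocycle there. It is unramified because $f(x)=0$. The invariant of
$\gamma$ is the pairing of this unramified class with the residue of $c^*$, namely
$\langle f(y),c^*(x)\rangle=\langle f(y),w_0\rangle$.

Now let $v\in S\setminus\{P\}$, and restrict to any decomposition group above $v$. By Lemma
\ref{lem:coh}(1) we have $c=\partial t$ for some $t\in V$. Then $f+\psi\cup t$ is a cocycle, hence also a
coboundary. So $\gamma$ is cohomologous to $\psi\cup z_v$, where
\[
z_v(g)=z(g)+\langle t,c^*(g)\rangle
\]
is a homomorphism. If $v\in\Sigma$, then $\psi=0$ and the invariant vanishes. If $v\in S'$, then $z_v$ is
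unramified, and $z_v(\Frob_v)=\beta(\Frob_v)$ because $c(\Frob_v)=(\tb(\Frob_v)-1)t$. The invariant is then
$\beta(\Frob_v)$ if $\psi$ ramifies at $v$, and zero otherwise. The only ramified places of $\psi$ are $Q$
and $Q'$. Since the local invariants add up to zero, the lemma follows.
\end{proof}

\subsection{The distribution of $\beta(\Frob_Q)$}

Let $B\subseteq\Rb$ be the additive group generated by the elements $\tb(g)+\tb(g)^{-1}$, for $g\in\Gamma$.
Let $Y_0$ be its image in $Y$.

\begin{lemma}\label{lem:equi}
Let $\mathcal{B}\subseteq Y$ contain at most a proportion $\delta$ of each coset of $Y_0$. If $C_0$ is large
enough, there are $O(\delta q^{d'}/d')$ primes $Q\in\cQ$ such that $\beta(\Frob_Q)\in\mathcal{B}$ for every
choice of $\Frob_Q$.
\end{lemma}
\begin{proof}
The value of the quadruple $(\tb,c,c^*,z)$ at $gg'$ is determined by its values at $g$ and $g'$. Its image is
therefore a finite quotient group $\cG$ of $\pi_1(U\setminus\{P\})$. The $k$-dimensions of $\Rb,V,V^*,Y$ are
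bounded, and $\zeta$ has degree at most $\nu\,m(e)$ over $\F_2$. Hence $\#\cG\le2^{O(m(e))}$. Let $\cG_0$ be
the image of the geometric fundamental group.

Over $\Fb_q$, the curve corresponding to $\cG$ is a Galois cover of $2$-power degree of the fixed curve cut
out by $\rho^\sharp\bmod\lambda R$. This cover is tame, and it ramifies only above $\Sigma\cup\{P\}$. By
Riemann--Hurwitz its genus is $O(d\,\#\cG_0)$. So, for large $C_0$, the relative error in Theorem
\ref{thm:cheb} with $n=d'$ is $O(1)$.

Given $g$, put $x'=gxg^{-1}$. Both $x$ and $x'$ lie in the kernel of $\tb$, and we have $c(x')=gv_0$ and
$c^*(x')=gw_0$. By \eqref{eq:z}, their commutator maps to $(1,0,0,a)\in\cG_0$, where
\[
a=\langle v_0,gw_0\rangle+\langle gv_0,w_0\rangle
\]
is the image of $\tb(g)^{-1}+\tb(g)$ in $Y$. Thus $\cG_0$ contains $(1,0,0,a)$ for every $a\in Y_0$.
Multiplication by this element adds $a$ to $\beta$. It follows that, in the coset of $\cG_0$ of degree $d'$,
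the elements with $\beta\in\mathcal{B}$ have proportion at most $\delta$. We conclude by applying Theorem
\ref{thm:cheb} to the union of the conjugacy classes contained in this set.
\end{proof}

\begin{lemma}\label{lem:sz}
A non-zero polynomial of degree $n$ on $R\otimes\Fb_2$ vanishes on at most a proportion $n\,2^{-m(e)/2}$ of
each coset of $B$ in $\Rb$.
\end{lemma}
\begin{proof}
Let $k_0=\F_2(\eta+\eta^{-1})$. The field $\F_2(\eta)$ has $2^{m(e)}$ elements and degree at most $2$ over
$k_0$, so $\#k_0\ge2^{m(e)/2}$. Since $\tb(\phi^\nu)=\eta$, the group $B$ contains
\[
\eta^j\tb(g)+\eta^{-j}\tb(g)^{-1}
\]
for all $g$ and $j$. Adding the cases $j=1$ and $j=-1$ shows that $B$ is a $k_0$-vector space. As
$\eta\ne\eta^{-1}$, the cases $j=0$ and $j=1$ show that the $k$-span of $B$ contains every $\tb(g)$. So $B$
contains a $k$-basis of $\Rb$.

Each coset of $B$ is a disjoint union of translates of the $k_0$-span of this basis. In the corresponding
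coordinates, such a translate is a product of sets of size $\#k_0$. The Schwartz--Zippel bound on each
translate gives the claim.
\end{proof}

\section{Proof of Theorems \ref{thm:simple} and \ref{thm:roots}}\label{sec:proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}

Divide $\cQ$ into $O(1)$ classes according to the image of $Q$ in
$\prod_{v\in\Sigma\cup\{P\}}K_v^\times/K_v^{\times2}$. It suffices to treat one class. Fix $Q_0$ in this class,
and write $M=M_{Q_0}$ and $b=b(d)$. For large $C_0$ the bound to be proved is at least $1$, so we may
disregard $Q_0$ itself.

\medskip\noindent\textit{Step 1: the zeros lie in a smaller disc.}
Let $\tau=[\zeta]+u_0$ be a zero of some $L_{PEQ}$, with $|u_0|<1$. By Lemma \ref{lem:zero} and \eqref{eq:M}, the
polynomial $\det(T^d\rho'(y)-1)$ takes at $\tau$ a value divisible by $2$. Expand this polynomial in powers of
$u$. Its first unit coefficient occurs in some degree $\mu\le rb$, as in the proof of Lemma \ref{lem:mod2}, and
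the earlier coefficients are divisible by $\lambda$. If we had $|u_0|^\mu>|\lambda|$, the value at $\tau$ would have
absolute value $|u_0|^\mu>|2|$. Hence
\begin{equation}\label{eq:disc}
|u_0|^{rb}\le|\lambda|.
\end{equation}
Choose an integer $n_0\ll b$ such that \eqref{eq:disc} implies $|u_0|^{n_0}<|4|$. Let $M^\circ(u)$ be the sum of the
terms of $M$ of degree less than $n_0$ in $u$.

\medskip\noindent\textit{Step 2: a hypersurface.}
On $A[\eps]$, the polynomials $\det X$ and $\Tr(\adj(X)X')$ are non-zero and coprime. Indeed, the irreducible
factors of $\det X$ are the determinants of the blocks. If one block has corank one and the others are
invertible, then $\adj(X)$ is a non-zero element of $A$, so $\Tr(\adj(X)X')\ne0$ for some $X'\in A$.

Substitute $X+\eps X'=M^\circ(u)+4h$, where $h$ is a variable in $A[\eps]$. For polynomials in $(u,h)$ this is an
invertible change of variables. We obtain coprime polynomials $p_1(u,h)$ and $p_2(u,h)$, of degree at most $rn_0$
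in $u$ and at most $r$ in $h$. Let $\Phi_0(h)$ be their resultant with respect to $u$; if neither involves $u$, take
$\Phi_0=p_1$. Then $\Phi_0$ is non-zero, has degree $O(b)$, and vanishes at $h$ whenever
$p_1(u,h)=p_2(u,h)=0$ for some $u$.

Next, let $\mathcal{T}$ be the set of $\tau$ in the disc \eqref{eq:disc} such that $\tau/\alpha$ is a root of unity. The
ratio $\xi$ of two such elements is a root of unity with $|\xi-1|^{rb}\le|\lambda|$. Its order is therefore a power
of $2$ of size $O(b)$, and $\#\mathcal{T}\ll b$. For $\tau\in\mathcal{T}$, let $\Phi_\tau(h)$ be the determinant of
$M(\tau)+4h$ modulo $\eps$. This is a non-zero polynomial of degree $r$.

Put $\Phi=\Phi_0\prod_{\tau\in\mathcal{T}}\Phi_\tau$. By Lemma \ref{lem:span}, an $\cO$-basis of $R$ gives coordinates on
$A[\eps]$. We rescale $\Phi$ so that its largest coefficient in these coordinates has absolute value $1$. Its reduction
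$\overline\Phi$ is then a non-zero polynomial of degree $O(b)$ on $R\otimes\Fb_2$.

\medskip\noindent\textit{Step 3: counting primes.}
Let $Q\ne Q_0$ be in our class, and suppose that $L_{PEQ}$ has an exceptional zero $\tau=[\zeta]+u_0$ reducing to
$\zeta$. By Lemma \ref{lem:recip} we can write $M_Q=M+4h_Q$. Let $\overline{h}_Q$ be the image of $h_Q$ in $\Rb$. For
$a,a'\in R\otimes\cO'$, define $h_1$ and $h_2$ by
\[
(1+4a)\,M_Q(\tau)\,(1+4a')=M^\circ(u_0)+4h_1=M(\tau)+4h_2.
\]
By the choice of $n_0$, both $h_1$ and $h_2$ lie in $R\otimes\Zb$, and both reduce to
\[
\overline{h}_Q+\overline a\,\Mb+\Mb\,\overline{a}'.
\]
We apply Lemma \ref{lem:zero} and the multiplicativity of the determinant over $\Qb[\eps]$. If $\tau$ is a multiple
zero we get $\Phi_0(h_1)=0$, and if $\tau\in\mathcal{T}$ we get $\Phi_\tau(h_2)=0$. In either case $\overline\Phi$ vanishes
at the common reduction. Since $a$ and $a'$ are arbitrary, $\overline\Phi$ vanishes on the whole fibre of $\Rb\to Y$
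through $\overline{h}_Q$.

Let $\mathcal{B}_0$ be the set of elements of $Y$ on whose fibre $\overline\Phi$ vanishes identically. A coset of $B$ maps
onto a coset of $Y_0$ with fibres of equal size. By Lemma \ref{lem:sz}, the set $\mathcal{B}_0$ thus contains a proportion
$O(b\,2^{-m(e)/2})$ of each coset of $Y_0$. Fix a choice of $\Frob_{Q_0}$. By Lemma \ref{lem:recip},
\[
\beta(\Frob_Q)\in\mathcal{B}_0+\beta(\Frob_{Q_0})
\]
for every choice of $\Frob_Q$. Lemma \ref{lem:equi} now gives the required bound. \qed

\subsection{The factorisation of a typical conductor}

Put $\cL=\log N$ and $\kappa=\cL^{-1/5}$.

\begin{lemma}\label{lem:typical}
All but $O(q^N\cL^{-1/10})$ elements $D\in\cD(N)$ have the following properties.
\begin{enumerate}
\item $D$ has at most $\cL^2$ prime factors, and $b(\deg P)\le\cL^2$ for each of them.
\item The degrees of any two distinct prime factors have greatest common divisor at most $\cL^3$.
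\item Every prime factor $P$ satisfies $m(\deg P)\le\kappa^2N$.
\item At least two prime factors have degree at least $\kappa N$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $O(q^N/d)$ pairs $(D,P)$ with $P\mid D$ and $\deg P=d$. Likewise, there are $O(q^N/(d_1d_2))$ elements $D$ with
distinct prime factors of degrees $d_1$ and $d_2$.

The total number of prime factors of all $D$ is thus $O(q^N\cL)$, so $O(q^N/\cL)$ elements have more than $\cL^2$ of
them. The sum of $1/d$ over $d\le N$ with $b(d)>\cL^2$ is $O(1/\cL)$. This deals with (1). The number of exceptions to
(2) is
\[
\ll q^N\sum_{n>\cL^3}(\cL/n)^2\ll q^N/\cL.
\]

Let $\omega(d)$ be the number of prime divisors of the integer $d$. The unit group modulo $d/b(d)$ is a product of at
least $\omega(d)-1$ cyclic groups of even order, so $m(d)\le4d\,2^{-\omega(d)}$. We also have the classical estimate
$\sum_{d\le N}2^{-\omega(d)}\ll N\cL^{-1/2}$, see \cite[Chapter II.6]{Ten}. The number of exceptions to (3) is therefore
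\[
\ll q^N\sum_{d\le N}\frac1d\cdot\frac{m(d)}{\kappa^2N}\ll q^N\kappa^{-2}\cL^{-1/2}=q^N\cL^{-1/10}.
\]

Finally, consider the total degree of the prime factors of $D$ of degree less than $\kappa N$. Its sum over all $D$ is
$O(q^N\kappa N)$, so it exceeds $\sqrt\kappa N$ for only $O(q^N\sqrt\kappa)$ elements. Any other $D$ that fails (4) has a
prime factor of degree at least $(1-\sqrt\kappa)N$. There are $O(q^N\sqrt\kappa)$ such $D$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $N$ is large, and we only consider $D$ with the properties of Lemma \ref{lem:typical}. There are
$O(\cL^{30})$ elements $\zeta$ of level at most $\cL^{15}$. By Lemma \ref{lem:mod2}(1) and property (1), each of them is the
reduction of $O(\cL^4)$ zeros of $L_D$. This accounts for $O(\cL^{34})$ zeros. It remains to show that few $D$ have an
exceptional zero of level $e>\cL^{15}$.

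Suppose that $D$ has such a zero, with reduction $\zeta$. By Lemma \ref{lem:mod2}(2), some prime $P\mid D$ has degree $d$
divisible by $e$. By property (2), no other prime factor has degree divisible by $e$. By property (4), we can write
$D=PEQ$, where $Q$ is a prime of degree $d'\ge\kappa N$. Property (3) gives $m(e)\le m(d)\le\kappa^2N$, so
$d'\ge C_0(m(e)+\log d)$ for large $N$. All the hypotheses of Proposition \ref{prop:key} hold, and $b(d)\le\cL^2$.

We sum the bound of that proposition over $e$, $\zeta$, $d$, $P$, $d'$ and $E$. With $e$ running over odd integers, the
number of such $D$ is
\[
\ll\sum_{e>\cL^{15}}e\sum_{\substack{d\le N\\ e\mid d}}\frac{q^d}{d}\sum_{d'\le N-d}q^{N-d-d'}\cdot\cL^2\,2^{-m(e)/2}\,\frac{q^{d'}}{d'}
\ll q^N\cL^4\sum_{e>\cL^{15}}2^{-m(e)/2}.
\]
If $m(e)=m$, then $e$ divides $2^m-1$. So $2^m>\cL^{15}$, and by the divisor bound there are $O(2^{m/6})$ such $e$. The last
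sum is thus
\[
\ll\sum_{2^m>\cL^{15}}2^{-m/3}\ll\cL^{-5}.
\]
We have discarded only $O(q^N/\cL)$ further elements $D$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:simple} and \ref{thm:roots}]
Each $\chi\in\cX(N)$ is $\chi_D$ with $\deg D=N-O(1)$. The polynomial $L(\rho\otimes\chi,T)$ divides $L_D$, and $L_D$ is the
product of the corresponding polynomials for the irreducible constituents of $\rho$. Theorem \ref{thm:simple} follows by
applying Theorem \ref{thm:main} to the semisimplification of $\rho$. Theorem \ref{thm:roots} follows by applying it to each
constituent separately; this proves the same bound for the zeros of $L_D$. In both cases the implied constant is absorbed
by the extra factor $\log N$ when $N$ is large.
\end{proof}

\begin{remark}\label{rmk:limit}
The proof locates the possible exceptions: for almost all $\chi$, every zero of level greater than $(\log N)^{15}$ is
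simple. It gives no information on the simplicity of zeros of small level. There, many ramified primes contribute to the
same cluster, and the field $k_0$ in Lemma \ref{lem:sz} may be small.
\end{remark}

\section{Automorphic $L$-functions and Mordell--Weil ranks}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:aut}]
Fix an isomorphism $\mathbb{C}\cong\Qb$. Lafforgue's theorem \cite[Th\'eor\`eme VI.9]{Laf} gives a bijection, preserving
$L$-functions, between cuspidal representations of $\GL_r(\mathbb{A}_K)$ with central character of finite order and
irreducible Galois representations of degree $r$ with determinant of finite order. It is compatible with twisting.
Twisting by characters of the form $a^{\deg}$ extends it to all cuspidal representations, provided that we choose the
isomorphism so that the finitely many constants $a$ involved are $2$-adic units, or else allow representations of the Weil
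group.

In all cases we can write $L(s,\pi\otimes\chi)=L(\rho\otimes\chi,aq^{-s})$ and
$L(s,\pi'\otimes\chi)=L(\sigma\otimes\chi,a'q^{-s})$, where $\rho,\sigma$ are irreducible Galois representations and $a,a'$ are
non-zero constants independent of $\chi$. Part (1) follows from Theorem \ref{thm:simple} and Lemma \ref{lem:basic}.

For part (2), recall that the zeros of $L(\rho\otimes\chi,T)$ and $L(\sigma\otimes\chi,T)$ are $2$-adic units. So there are no
common zeros unless $a'/a$ is a unit. In that case we absorb $a'/a$ into $\sigma$ by an unramified twist and assume $a=a'$.
Then $\rho\not\cong\sigma$, by strong multiplicity one. A common zero is a multiple zero of
$L((\rho\oplus\sigma)\otimes\chi,T)$, so Theorem \ref{thm:simple} applies.
\end{proof}

\begin{remark}
As this proof shows, the identification of automorphic and Galois $L$-functions in the introduction is to be understood up
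to a rescaling of $T$ when the central character has infinite order.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Choose $\rho$ so that $\rho^\vee(1)=V_2\mathbf{A}\otimes\Qb$, where $V_2\mathbf{A}$ is the rational Tate module. Take $\Sigma$
to contain the places of bad reduction, and let $\chi=\chi_D$ with $\deg D\ge1$. For every $n$, Kummer theory gives an
injection
\[
\mathbf{A}^\chi(K\F_{q^n})\otimes\mathbb{Q}_2\hookrightarrow H^1(U_D\otimes\F_{q^n},V_2\mathbf{A}^\chi)
=H^1(\overline{U_D},V_2\mathbf{A}^\chi)^{F^n=1}.
\]
The equality holds because $V_2\mathbf{A}^\chi$ has no geometric invariants. By Poincar\'e duality, the eigenvalues of $F$ on
$H^1(\overline{U_D},V_2\mathbf{A}^\chi)$ are the zeros of $L_D$. The rank of $\mathbf{A}^\chi(K\F_{q^n})$ is therefore at most
the number of zeros of $L_D$ that are roots of unity. This number does not depend on $n$. By the proof of Theorem
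\ref{thm:roots} with $\alpha=1$, it is at most $(\log N)^{35}$ for almost all $\chi\in\cX(N)$.
\end{proof}

\end{document}
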